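\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Symp}{\mathrm{Sp}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[Jacobians and powers of an elliptic curve]
{A sharp genus bound for Jacobians isogenous, away from finitely many
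primes, to a power of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $g\ge4$ and a positive definite rational $g\times g$ matrix $S$, we
show that the modular family with period matrices $zS$ contains only
finitely many Jacobians. We deduce that there is an integer $M_g$ such
that, for elliptic curves $E$ with transcendental $j$-invariant, no
isogeny from $E^g$ to a Jacobian has degree prime to $M_g$. Both
statements fail for $g\le3$. We also prove a version for elliptic curves
over number fields.
\end{abstract}

\maketitle

\section{Introduction}
\label{S:intro}

For a point $Z$ of the Siegel upper half-space $\HH_g$, let $A(Z)$ be
the principally polarized abelian variety $\CC^g/(\ZZ^g+Z\ZZ^g)$. Every
positive definite symmetric rational matrix $S$ gives a family $A(zS)$,
$z\in\HH_1$, of products of isogenous elliptic curves. We determine which
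of these families consist generically of Jacobians, and we apply the
answer to isogenies between Jacobians and powers of an elliptic curve.
A \emph{Jacobian} always means the Jacobian of a smooth connected complex
projective curve.

Ekedahl and Serre~\cite{ES} asked in which dimensions a Jacobian can be
isogenous, or isomorphic, to a product of elliptic curves. Moonen and
Oort~\cite[\S6]{MO} raised the corresponding question for families,
which for powers of a varying elliptic curve is a case of the
Coleman--Oort problem. The families $A(zS)$ are the basic examples. They
appear in the work of Earle~\cite{Earle} in genus~$2$, and of
Gonz\'alez-Aguilera and Rodr\'iguez~\cite{GR} in every dimension.

Let $E$ have transcendental $j$-invariant. For $g\le3$ there are many
Jacobians isogenous to $E^g$. In the other direction, after work of
Kukulies~\cite{Kuk}, Theorem~A of Lu and Zuo~\cite{LZ} states that the
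relevant modular curves do not lie generically in the Torelli locus when
$g\ge12$. De Gaay Fortman and Schreieder~\cite{GS} deduce from it that
$E^g$ is not isogenous to a Jacobian for $g\ge12$, and is not isomorphic
to one for $g\ge2$. See also the recent preprint~\cite{CO} on Shimura
curves in the Torelli locus.

Small genera require other methods. Shimura families of curves exist in
every genus from $4$ to $7$ (see~\cite{MO}), so no theorem about all
Shimura curves applies there. The preprint~\cite{LTZ} asserts that for
$g\ge4$ no Shimura curve with strictly maximal Higgs field lies
generically in the nonhyperelliptic locus. However, Bouchet, Hanselman,
Pieper, and Schiavone~\cite{BHPS} have since found a compact curve of
exactly this kind in genus~$4$. Our proofs use none of these results.

\begin{theorem}
\label{T:lines}
Let $g\ge4$ and let $S$ be a positive definite symmetric rational
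$g\times g$ matrix. The $z\in\HH_1$ for which $A(zS)$ is a polarized
Jacobian form finitely many orbits under a congruence subgroup of
$\SL_2(\ZZ)$.
\end{theorem}

If $E$ is an elliptic curve without complex multiplication over a number
field, Serre~\cite{Serre} showed that there is an integer $N_E>0$ such
that the Galois action on $E[n]$ has image $\GL_2(\ZZ/n\ZZ)$ whenever $n$
is prime to $N_E$. The isogeny in the next theorem need not respect any
polarization.

\begin{theorem}
\label{T:main}
For every $g\ge4$ there is a positive integer $M_g$ with the following
properties. Let $E$ be a complex elliptic curve and let $\varphi$ be an
isogeny from $E^g$ to a Jacobian.
\begin{enumerate}
\item If $j(E)$ is transcendental, then $\deg\varphi$ is not prime to
$M_g$. More precisely, for some prime $p\mid M_g$, the $p$-primary part
of $\ker\varphi$ is not contained in $D^g$ for any finite cyclic subgroup
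$D$ of $E$.
\item If $E$ is defined over a number field and $j(E)$ is nonintegral at
a place above a prime $\ell\nmid M_g$, then $\deg\varphi$ is not prime to
$\ell M_gN_E$.
\end{enumerate}
\end{theorem}

Part (2) covers every $E$ over $\QQ$ with $j(E)\notin\ZZ[1/M_g]$.
Applying part (1) to the quotient of $(\CC/(\ZZ+\tau\ZZ))^g$ by
$\prod\langle1/d_i\rangle$ gives a statement with no excluded primes.

\begin{corollary}
If $g\ge4$ and $j(\tau)$ is transcendental, then no product
$\prod_{i=1}^g\CC/(\ZZ+d_i\tau\ZZ)$ with positive integers $d_i$ is
isomorphic to a Jacobian, even as an unpolarized variety.
\end{corollary}

The bound $g\ge4$ is optimal in all three statements. We do not compute
$M_g$, and we do not decide whether the isogenies left over by
Theorem~\ref{T:main} can exist.

Section~\ref{S:periods} puts the period matrices in the form $\tau S+R$.
Section~\ref{S:lines} treats $R=0$ by comparing two descriptions of the
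lattice with Gram matrix $S$, one from a degenerate member of the family
and one from a real member. Section~\ref{S:translates} reduces to $R=0$
when the denominator of $R$ avoids a finite set of primes.
Theorem~\ref{T:main} is proved in Section~\ref{S:proof}, and
Section~\ref{S:examples} contains examples.

\section{Period matrices and modular forms}
\label{S:periods}

Assume $g\ge2$, and write $e(x)=\exp(2\pi ix)$. Let $\cT\subset\HH_g$ be
the set of $Z$ for which $A(Z)$ is a polarized product of one or more
Jacobians. Let $\cD$ be the set of $Z$ for which $A(Z)$ is a nontrivial
polarized product. Then $A(Z)$ is a polarized Jacobian exactly when
$Z\in\cT\setminus\cD$.

Both $\cT$ and $\cD$ are preimages of closed subvarieties, defined over
$\QQ$, of the moduli space of principally polarized abelian varieties;
for $\cT$ see~\cite{Hoyt}. The Satake compactification of that space over
$\ZZ$ is $\operatorname{Proj}$ of the ring of Siegel modular forms with
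integral Fourier coefficients~\cite[Ch.~V]{FC}. So each of the two sets
is cut out by such forms. In particular, $\cT$ is the common zero set of
a collection $\cI$ of modular forms for $\Symp_{2g}(\ZZ)$, of weights
divisible by $12$, with expansions
\[
F(Z)=\sum_T a_F(T)\,e(\tr TZ),\qquad a_F(T)\in\ZZ .
\]
Here $T$ runs over the positive semidefinite half-integral matrices.

Let $S$ and $R$ be rational symmetric matrices, with $S$ positive
definite. Call a positive integer $N$ a \emph{level} for $(S,R)$ if the
matrices
\[
NS,\quad NR,\quad NS^{-1},\quad NS^{-1}R,\quad NRS^{-1}R
\]
are integral.

\begin{lemma}
\label{L:periods}
Let $E=\CC/(\ZZ+\tau\ZZ)$ have no complex multiplication, and let
$\varphi$ be an isogeny from $E^g$ to a principally polarized abelian
variety $A$. Then $A\cong A(\tau S+R)$ for a pair $(S,R)$ of level
$\deg\varphi$. If the $p$-primary part of $\ker\varphi$ lies in the
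subgroup $(\QQ/\ZZ)^g$ of $E^g$, then $R$ is $p$-integral.
\end{lemma}

\begin{proof}
Write $A=\CC^g/\Lambda$, where $\Lambda$ contains
$\Lambda_0=\ZZ^g+\tau\ZZ^g$ with index $N=\deg\varphi$. Let $H$ be the
Hermitian form of the polarization. For $x,y\in\QQ^g$ and $w=H(x,y)$, the
imaginary parts of $w$, $\tau w$, $\bar\tau w$, and $\tau\bar\tau w$ are
rational. As $\tau$ is not quadratic, this forces $\Imag w=0$. Thus
$\Lambda\cap\QQ^g$ is a primitive Lagrangian sublattice of $\Lambda$.

Extend a basis of $\Lambda\cap\QQ^g$ to a symplectic basis of $\Lambda$,
and use the first $g$ vectors as coordinates on $\CC^g$. This change of
coordinates is rational, so it preserves $\QQ^g$ and $\tau\QQ^g$. The
period matrix is therefore $\tau S+R$ with $S$ and $R$ rational. Since it
lies in $\HH_g$, both are symmetric and $S$ is positive definite.

Now $\Lambda=\{(u+Rv)+\tau Sv: u,v\in\ZZ^g\}$. The three maps sending
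$x+\tau y$ to $x$, to $y$, and to $\tau x$ preserve $\Lambda_0$, so their
multiples by $N$ preserve $\Lambda$. The first shows that $NR$ is
integral and the second that $NS$ is. The third shows that
$NS^{-1}(u+Rv)$ and $NRS^{-1}(u+Rv)$ are always integral. So $N$ is a
level.

Under the last hypothesis, $\Lambda\otimes\ZZ_{(p)}$ is generated by
$\Lambda_0$ and $\Lambda\cap\QQ^g$. It is therefore stable under
$x+\tau y\mapsto x$, and so $R$ is $p$-integral.
\end{proof}

\begin{lemma}
\label{L:modular}
If $N$ is a level for $(S,R)$ and $F\in\cI$ has weight $k$, then
\begin{equation}
\label{EQ:restriction}
F(zS+R)=\sum_T a_F(T)\,e(\tr TR)\,q^{\tr TS},\qquad q^{c}=e(cz),
\end{equation}
is a modular form of weight $kg$ for $\Gamma(N)$.
\end{lemma}

\begin{proof}
To $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in
$\SL_2(\ZZ)$ attach the rational symplectic matrix
\[
\tilde\gamma=
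\begin{pmatrix}I&R\\0&I\end{pmatrix}
\begin{pmatrix}aI&bS\\cS^{-1}&dI\end{pmatrix}
\begin{pmatrix}I&-R\\0&I\end{pmatrix}.
\]
It sends $zS+R$ to $\gamma(z)S+R$, with automorphy factor $(cz+d)I$. Its
four blocks are $aI+cRS^{-1}$, $bS+(d-a)R-cRS^{-1}R$, $cS^{-1}$, and
$dI-cS^{-1}R$, and these are integral for $\gamma\in\Gamma(N)$. This
gives the transformation law. Holomorphy at the cusps follows from
Koecher's principle applied to the forms $F|\tilde\gamma$.
\end{proof}

\section{Families with period matrix $zS$}
\label{S:lines}

\begin{proposition}
\label{P:lines}
Let $g\ge4$ and let $S$ be a positive definite symmetric rational matrix.
If $zS\in\cT$ for all $z\in\HH_1$, then $zS\in\cD$ for all $z\in\HH_1$.
\end{proposition}

Theorem~\ref{T:lines} follows at once. If the family lies in $\cT$, it
contains no Jacobians. Otherwise $F(zS)$ is a nonzero modular form for
some $F\in\cI$, and it has finitely many zeros modulo $\Gamma(N)$.

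The proof of the proposition uses the conorms of Conway and
Sloane~\cite{CS}. Let $Q$ be a positive definite real quadratic form on a
lattice $L$. For $\xi\in L/2L$, let $v(\xi)$ be the minimum of $Q$ on
$\xi$. Regard the nonzero homomorphisms $L/2L\to\ZZ/2\ZZ$ as real
functions with values in $\{0,1\}$. By Fourier analysis they form a basis
of the real functions on $L/2L$ that vanish at $0$. The coordinates of
$v$ in this basis are the \emph{conorms} of $Q$. Let $\kappa(Q)$ be the
number of nonzero conorms. It depends only on $(L,Q)$ up to isometry and
scaling. We view symmetric matrices as forms on $\ZZ^g$.

\begin{lemma}
\label{L:conorms}
Suppose $Q=\sum_r c_r\lambda_r^2$, with $c_r>0$ and linear forms
$\lambda_r\colon L\to\ZZ$. Suppose every class in $L/2L$ contains an $x$
with $|\lambda_r(x)|\le1$ for all $r$. Then $\kappa(Q)$ is the number of
distinct nonzero reductions modulo $2$ of the $\lambda_r$.
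\end{lemma}

\begin{proof}
On a class $\xi$, the form $Q$ is at least the sum of those $c_r$ for
which $\lambda_r$ is odd on $\xi$. By hypothesis this bound is attained.
Hence $v=\sum_r c_r(\lambda_r\bmod2)$, and no cancellation occurs because
the $c_r$ are positive.
\end{proof}

The next lemma is a form of the classical fact that the monodromy lattice
of a degenerating curve comes from a graph. Gwena~\cite{Gwena} used this
fact in a similar way to show that certain abelian varieties are not
Jacobians.

\begin{lemma}
\label{L:cusp}
Let $S$ be rational and positive definite. If $zS$ lies in $\cT$ for all
$z$ and lies outside $\cD$ for some $z$, then $\kappa(S)\le3g-3$.
\end{lemma}

\begin{proof}
Choose a level $N\ge3$ for $(S,0)$. Through $\gamma\mapsto\tilde\gamma$,
the family $A(zS)$ descends to the modular curve $Y(N)$, and it is
algebraic by Borel's theorem~\cite{Borel}. Its geometric generic fiber is
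a polarized Jacobian. So over a finite cover of $X(N)$ there is a family
of stable curves whose generic Jacobian is the pullback of our family.
Let $\mu$ be the monodromy around a point above the cusp $\infty$. We
compute in two ways the form $|\langle x,\mu x-x\rangle|$ on the first
homology of a nearby fiber, modulo its radical.

First, $\mu$ is induced by $z\mapsto z+m$ for some $m>0$, so the form is
$mS$ on $\ZZ^g$. Second, let $G$ be the dual graph of the stable fiber.
By the Picard--Lefschetz formula the form is $\sum_r c_rx_r^2$ on
$H_1(G,\ZZ)$. Here $r$ runs over the edges, $x_r$ is the coefficient of
$r$ in $x$, and $c_r>0$ is the thickness of the corresponding node.

Every class in $H_1(G,\ZZ/2\ZZ)$ is a sum of edge-disjoint cycles.
Orienting them gives a lift with all $|x_r|\le1$, so
Lemma~\ref{L:conorms} applies. Finally, a stable curve of genus $g$ has
at most $3g-3$ nodes.
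\end{proof}

\begin{lemma}
\label{L:real}
Let $Y$ be a positive definite real symmetric matrix. If $A(iY)$ is a
polarized Jacobian, then $\kappa(Y)$ or $\kappa(Y^{-1})$ equals
$g(g+1)/2$.
\end{lemma}

\begin{proof}
Let $A(iY)=\Jac C$. Complex conjugation on $\CC^g$ induces a real
structure $c$ on the polarized variety $A(iY)$. By the strong Torelli
theorem~\cite[Thm.~12.1]{Milne}, every isomorphism of polarized Jacobians
comes, up to sign, from an isomorphism of curves. So $c$ or $-c$ is
induced by an antiholomorphic automorphism $\sigma$ of $C$. Since
$\sigma^2$ acts trivially on homology, $\sigma$ is an involution.

The fixed locus of either of $\pm c$ has $2^g$ components. On the other
hand, if a real curve has $s$ ovals, then the real locus of its Jacobian
has $2^{s-1}$ components when $s>0$, and at most $2$ when
$s=0$~\cite[\S3]{GH}. Hence $\sigma$ has $g+1$ ovals
$\gamma_0,\dots,\gamma_g$. So many disjoint circles must disconnect $C$,
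and they cut it into two halves exchanged by $\sigma$. Let $P$ be the
closure of one half. It has Euler characteristic $1-g$ and $g+1$ boundary
circles, so it has genus $0$.

For $x\in\RR^{g+1}$, let $h_x$ be the harmonic function on $P$ with value
$x_r$ on $\gamma_r$. By Schwarz reflection, $\frac12dh_x$ extends to a
harmonic form $\eta_x$ on $C$ with $\sigma^*\eta_x=-\eta_x$. Since $P$
has genus $0$, the group $H_1(C,\ZZ)$ is generated by the ovals and by
the doubles of arcs from $\gamma_0$ to $\gamma_r$. The periods of
$\eta_x$ on these cycles are $0$ and $x_r-x_0$. The anti-invariant part
of $H^1(C,\RR)$ has dimension $g$, so $x\mapsto\eta_x$ identifies
\[
L=\ZZ^{g+1}/\ZZ(1,\dots,1)
\]
with the anti-invariant part of $H^1(C,\ZZ)$.

Let $h_r$ be the function $h_x$ for the $r$th unit vector. It is positive
inside $P$ and vanishes on $\gamma_s$ for $s\ne r$. By Hopf's lemma its
outward normal derivative is negative on $\gamma_s$, and Green's formula
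gives
\[
c_{rs}:=-\int_P dh_r\wedge{*dh_s}
=-\int_{\gamma_s}\frac{\partial h_r}{\partial\nu}>0 .
\]
The Dirichlet form has $(1,\dots,1)$ in its kernel, so the Hodge norm on
$L$ is
\[
\int_C\eta_x\wedge{*\eta_x}=\frac12\sum_{r<s}c_{rs}(x_r-x_s)^2 .
\]
Every class in $L/2L$ has a representative with entries in $\{0,1\}$. The
$g(g+1)/2$ forms $x_r-x_s$ are distinct and nonzero modulo $2$. By
Lemma~\ref{L:conorms}, this quadratic form has $\kappa=g(g+1)/2$.

Finally, the Hodge norm on $H^1(A(iY),\ZZ)$ has Gram matrix
$Y\oplus Y^{-1}$, and the two summands are the eigenlattices of $c$. One
of them is $L$.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{P:lines}}]
Suppose some $zS$ is not in $\cD$. Since $A(zS^{-1})\cong A(-z^{-1}S)$,
Lemma~\ref{L:cusp} applies to both $S$ and $S^{-1}$. The $z$ with
$zS\in\cD$ form a discrete set, so Lemma~\ref{L:real} applies to $Y=yS$
for some $y>0$. Therefore $g(g+1)/2\le3g-3$. This says that
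$(g-2)(g-3)\le0$, which is false for $g\ge4$.
\end{proof}

\section{Translates by rational matrices}
\label{S:translates}

We now study the vanishing of the series~\eqref{EQ:restriction} together
with its Galois conjugates. The argument follows the pattern of the
theory of vanishing sums of roots of unity~\cite{Mann,SA}, applied to the
leading terms of a power series.

\begin{proposition}
\label{P:translates}
For every $g\ge4$ there is a positive integer $M_g$ with the following
property. Let $S$ and $R$ be symmetric matrices, with $S$ positive
definite. Let $N$ and $n$ be positive integers such that $NS$ and $nR$
are integral and $n$ is prime to $M_g$. Let $K\supset\QQ(e(1/n))$ be a
complete nonarchimedean field with $|nM_g|=1$, and let $u\in K$ satisfy
$0<|u|<1$. Suppose that
\begin{equation}
\label{EQ:vanish}
\sum_T a_F(T)\,e(t\tr TR)\,u^{N\tr TS}=0
\end{equation}
for every $F\in\cI$ and every integer $t$ prime to $n$. Then
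$zS+R\in\cD$ for all $z\in\HH_1$.
\end{proposition}

Let $\cC$ be the closure of the set of Minkowski-reduced matrices. It is
a rational polyhedral cone of positive semidefinite matrices, and it
meets the $\GL_g(\ZZ)$-orbit of every positive definite
matrix~\cite[\S2]{Klingen}. Call a subspace $W$ of the space
$\Sym_g(\QQ)$ of rational symmetric matrices \emph{positive} if it
contains a positive definite element of $\cC$. Write $W_\ZZ$ for the
lattice of integral matrices in $W$, and put
$\HH_W=(W\otimes\CC)\cap\HH_g$.

For each positive $W$ with $\HH_W\not\subset\cT$, fix an $F_W\in\cI$ that
does not vanish identically on $\HH_W$. For a linear form $\chi$ on $W$,
let $b(\chi)$ be the sum of the $a_{F_W}(T)$ over those $T$ for which
$X\mapsto\tr TX$ restricts to $\chi$. This sum is finite because $W$
contains a positive definite matrix. The set
$X_W=\{\chi:b(\chi)\ne0\}$ is nonempty. Its elements are integral on
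$W_\ZZ$ and nonnegative on $\cC\cap W$.

\begin{lemma}
\label{L:finite}
There is a finite set $Y_W\subset X_W$ such that, for every positive
definite $S\in\cC\cap W$, each $\chi\in X_W$ that minimizes $\chi(S)$
belongs to $Y_W$.
\end{lemma}

\begin{proof}
Choose $B_1,\dots,B_r\in W_\ZZ$ that generate the cone
$\cC\cap(W\otimes\RR)$. Let $J\subset\{1,\dots,r\}$ be such that
$\sum_{i\in J}B_i$ is positive definite. The map
\[
X_W\to\ZZ_{\ge0}^J,\qquad \chi\mapsto(\chi(B_i))_{i\in J},
\]
has finite fibers. By Dickson's lemma its image has finitely many minimal
elements for the componentwise order. Let $Y_W$ be the union, over all
such $J$, of the preimages of these minimal elements.

A positive definite $S\in\cC\cap W$ can be written as
$\sum_{i\in J}s_iB_i$ with all $s_i>0$, and then $\sum_{i\in J}B_i$ is
positive definite. Any $\chi$ that minimizes $\chi(S)$ has minimal image
for this $J$.
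\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{P:translates}}]
We build a tree of positive subspaces with root $\Sym_g(\QQ)$. If
$\HH_W\subset\cT$, then $W$ has no children. Otherwise its children are
the positive subspaces of the form $\ker(\chi-\chi')$, with
$\chi\ne\chi'$ in $Y_W$, and we set
\[
m_W=(\#Y_W)!\ \prod_{\chi\in Y_W}|b(\chi)|
\prod_{\substack{\chi,\chi'\in Y_W\\ \chi\ne\chi'}}
\bigl[\ZZ:(\chi-\chi')(W_\ZZ)\bigr].
\]
The tree is finite, since the dimension drops at each step. Define $M_g$
to be the product of the $m_W$.

Now let $S$ and $R$ be as in the statement. The hypotheses and conclusion
are unchanged if we act on $(S,R)$ by $\GL_g(\ZZ)$, or add an integral
symmetric matrix to $R$. So assume $S\in\cC$. Among the vertices of the
tree that contain $S$ and an integral translate of $R$, choose $W$ of
least dimension, and replace $R$ by that translate. We claim that
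$\HH_W\subset\cT$.

Suppose not. For $F=F_W$, equation~\eqref{EQ:vanish} reads
\[
\sum_{\chi\in X_W}b(\chi)\,e(\chi(R))^t\,u^{N\chi(S)}=0 .
\]
Let $\chi_1,\dots,\chi_m\in Y_W$ be the forms that minimize $\chi(S)$,
and put $\omega_i=e(\chi_i(R))$. These are $n$th roots of unity. Since
$m!$ divides $M_g$, the integers $1,\dots,m$ are prime to $n$. Dividing
by $u^{N\chi_1(S)}$ and passing to the residue field of $K$, we get
\[
\sum_{i=1}^m b(\chi_i)\,\omega_i^t\equiv0\qquad(t=1,\dots,m).
\]
The $b(\chi_i)$ divide $M_g$, so they are nonzero in the residue field.
Hence the Vandermonde matrix $(\omega_i^t)$ is singular there, and
$\omega_i\equiv\omega_j$ for some $i\ne j$. As $|n|=1$, it follows that
$\omega_i=\omega_j$.

Put $\psi=\chi_i-\chi_j$, so that $\psi(S)=0$ and $\psi(R)\in\ZZ$. Write
$\psi(W_\ZZ)=d\ZZ$. Then $d$ divides $n\psi(R)$ and is prime to $n$, so
$d$ divides $\psi(R)$. After subtracting an element of $W_\ZZ$ from $R$,
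both $S$ and $R$ lie in the child $\ker\psi$ of $W$. This contradicts the
choice of $W$ and proves the claim.

Proposition~\ref{P:lines} now shows that $iS'\in\cD$ for every positive
definite $S'\in W$. By continuity the same holds for positive definite
$S'\in W\otimes\RR$. A holomorphic function on the tube domain $\HH_W$
that vanishes at all these points is zero. Therefore $\HH_W\subset\cD$,
and in particular $zS+R\in\cD$.
\end{proof}

\section{Isogenies from powers of an elliptic curve}
\label{S:proof}

We prove Theorem~\ref{T:main} with the integer $M_g$ of
Proposition~\ref{P:translates}. In both parts $E$ has no complex
multiplication, so Lemma~\ref{L:periods} writes the Jacobian as
$A(\tau S+R)$, where $(S,R)$ has level $N=\deg\varphi$. Assuming the
theorem fails, we verify the hypotheses of
Proposition~\ref{P:translates}. This gives $\tau S+R\in\cD$, which is
impossible for a Jacobian.

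\subsection{Transcendental $j$-invariants}

Suppose that for each $p\mid M_g$ the $p$-primary part of $\ker\varphi$
lies in $D_p^g$, with $D_p$ a cyclic $p$-group. The sum of the $D_p$ is
cyclic, so we may choose the uniformization $E=\CC/(\ZZ+\tau\ZZ)$ so that
this sum lies in $\QQ/\ZZ$. By Lemma~\ref{L:periods}, the denominator $n$
of $R$ is prime to $M_g$.

Let $F\in\cI$ have weight $k$. By Lemma~\ref{L:modular}, the function
\[
h(z)=F(zS+R)/\Delta(z)^{kg/12}
\]
belongs to the field $\mathcal F_N$ of modular functions of level $N$
with Fourier coefficients in $\QQ(e(1/N))$. This field is Galois over
$\QQ(j)$ with group $G=\GL_2(\ZZ/N\ZZ)/\{\pm1\}$~\cite[Ch.~6]{Lang}.
Being holomorphic on $\HH_1$, the function $h$ is integral over $\QQ[j]$.
Thus
\[
\Phi(X,j)=\prod_{\gamma\in G}(X-h^\gamma)
\]
lies in $\QQ[j][X]$.

Since $h(\tau)=0$, we have $\Phi(0,j(E))=0$. As $j(E)$ is transcendental,
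$\Phi(0,j)$ is the zero polynomial, and so $h=0$. Therefore the
series~\eqref{EQ:restriction} vanishes identically. Applying
$e(1/n)\mapsto e(t/n)$ to its coefficients gives~\eqref{EQ:vanish} in the
Laurent series field $K=\QQ(e(1/n))((u))$. This proves part~(1).

\subsection{Nonintegral $j$-invariants}

Suppose $N$ is prime to $\ell M_gN_E$, and take $n=N$. For $F\in\cI$,
define $h$ and $\Phi$ as above. Let $\mathcal O$ be the integral closure
of $\QQ[j]$ in $\mathcal F_N$, and let $\mathfrak m\subset\mathcal O$ be
the maximal ideal of functions that vanish at $\tau$.

The field $\mathcal O/\mathfrak m$ contains the values at $\tau$ of the
Fricke functions, which are the normalized $x$-coordinates of the nonzero
points of $E[N]$. Because $N$ is prime to $N_E$, these values generate an
extension of $\QQ(j(E))$ of degree at least $\#G$. Hence $\mathfrak m$ is
the only prime above $\mathfrak m\cap\QQ[j]$, and it is stable under $G$.
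Since $h\in\mathfrak m$, we obtain
\begin{equation}
\label{EQ:power}
\Phi(X,j(E))=X^{\#G}.
\end{equation}

Embed $\QQ(j(E))$ in $K=\CC_\ell$ so that $|j(E)|>1$, and embed
$\QQ(e(1/N))$ in any way. Then $|nM_g|=1$. By Tate's theory there is a
$u\in K$ with $0<|u|<1$ such that the $q$-expansion of $j$ takes the
value $j(E)$ at $q=u^N$~\cite[Ch.~15]{Lang}.

For $t$ prime to $N$, let $h_t$ be the series obtained from the expansion
of $h$ by applying $e(1/N)\mapsto e(t/N)$. Its coefficients are algebraic
integers, and $\Phi(h_t,j)=0$ as Laurent series in $q^{1/N}$.
Substituting $u$ for $q^{1/N}$ and using~\eqref{EQ:power}, we find that
$h_t(u)=0$. This is~\eqref{EQ:vanish}, and part~(2) follows.\qed

\section{Examples in small genus}
\label{S:examples}

Suppose $E=\CC/(\ZZ+\tau\ZZ)$ has no complex multiplication. The abelian
subvarieties of $A(\tau S^{-1})$ correspond to the subspaces of $\QQ^g$,
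and its Hermitian form is $S/\Imag\tau$. So $A(\tau S^{-1})$ is a
nontrivial polarized product exactly when the lattice $(\ZZ^g,S)$ is a
nontrivial orthogonal sum. In dimension at most $3$, every indecomposable
principally polarized abelian variety is a Jacobian~\cite{OU}. Together
with Theorem~\ref{T:lines}, this gives the classification announced in
the introduction: \emph{the general member of the family $A(zS)$ is a
polarized Jacobian if and only if $S$ is indecomposable and $g\le3$.}

To see that Theorem~\ref{T:main} fails for $g=2$ and $g=3$, let $M$ be
any positive integer and take
\[
S=\begin{pmatrix}2&1\\1&M+1\end{pmatrix}
\qquad\text{or}\qquad
S=\begin{pmatrix}2&1&0\\1&2&1\\0&1&M+1\end{pmatrix}.
\]
These lattices have minimum $2$ and determinant $gM+1$. In a nontrivial
orthogonal decomposition, the first $g-1$ basis vectors would lie in one
summand and would generate it. Then $g$ would divide $\det S$, which it
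does not. So $A(\tau S^{-1})$ is a Jacobian, and the natural isogeny to
it from $E^g$ has degree $gM+1$, which is prime to $M$.

\begin{remark}
The finite set in Theorem~\ref{T:lines} can be nonempty. Bring's curve of
genus $4$ has a period matrix of the form $\tau S$~\cite{RR}.
\end{remark}

\end{document}
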